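# Hammer's X-ray problem for directions in general position

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that X-rays in almost any d+2 directions determine every convex body in ℝ^d, whereas d+1 directions in general position never do. More precisely, a finite set of directions that fails to determine convex bodies is linearly equivalent to one with algebraic coordinates. For bodies with real-analytic boundary we obtain a complete classification: uniqueness fails exactly for subsets of finite root systems. In particular, any seven directions in ℝ³, no three coplanar, distinguish any two such bodies.

## 1. Introduction

Let d ≥ 2. A *convex body* is a compact convex subset of ℝ^d with nonempty interior. Its *X-ray* in direction u gives the length of its intersection with each line parallel to u. A finite set U of pairwise nonparallel directions *determines* a class of bodies if no two different members of the class have the same X-rays in all directions of U. Hammer [Ha] asked how many X-rays are needed to determine convex bodies.

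### Previous results

Gardner and McMullen [GM] solved the planar problem. A set U fails to determine planar convex bodies exactly when it consists of edge directions of an affinely regular polygon. So four directions with transcendental cross ratio suffice, and three never do. Discrete counterparts were proved by Gardner and Gritzmann [GG] for lattices, and by Huck [H1] and Huck and Spieß [HS] for planar quasicrystals.

In higher dimensions these theorems are applied slice by slice, as in [GG] and [H2]. This requires at least four exactly coplanar directions. It says nothing about directions in *general position*, meaning that any d or fewer of them are linearly independent.

Six directions in general position in ℝ³ can fail, and Gardner asks whether seven always suffice [G, §2.2 and Problem 2.1]. To my knowledge, for d ≥ 3 no finite set in general position, of any size, was known to determine convex bodies.

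### New results

We regard U as an ordered tuple. Two tuples are *equivalent* if an invertible linear map takes the lines of one to the corresponding lines of the other. Call U *irreducible* if it spans ℝ^d and does not lie in the union of two complementary nonzero subspaces. Any d+1 or more directions in general position are irreducible.

For irreducible U, let k(U) be the smallest subfield of ℝ containing the coordinates of some equivalent tuple (see §2). Write |·| for volume and δ(K,L) = |K△L|/|K|.

**Theorem A.** *A finite set of directions that is not equivalent to one with algebraic coordinates determines all convex bodies in ℝ^d. Moreover:*

1. *If U is irreducible and K ≠ L have the same X-rays in the directions of U, then*
$$[k(U):\mathbb Q]\le (2d(d+1))^d\,\delta(K,L)^{1-d}.$$
2. *For each m and ε > 0, only finitely many equivalence classes of irreducible m-tuples admit such a pair with δ(K,L) ≥ ε.*

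No regularity of the bodies is assumed. Any d+2 directions in general position are equivalent to
$$e_1,\dots,e_d,\quad(1,\dots,1),\quad(1,t_2,\dots,t_d).$$
By Theorem A they determine all convex bodies as soon as one t_i is transcendental. Thus **almost every set of d+2 directions determines all convex bodies**, and there are at most countably many exceptional classes in general position. An explicit example in ℝ³ is
$$(1,0,0),\ (0,1,0),\ (0,0,1),\ (1,1,1),\ (1,2,\pi).$$

A *reflection with root u* is a linear map that fixes a hyperplane pointwise and sends u to −u. Say that U is *of Coxeter type* if some finite subgroup of GL_d(ℝ) contains a reflection with root u for every u ∈ U. For d = 2 this is the condition of Gardner and McMullen. Call a convex body *analytic* if its boundary is a real-analytic hypersurface.

**Theorem B.** *A finite nonempty set of directions in ℝ^d fails to determine the class of analytic convex bodies if and only if it is of Coxeter type.*

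Any d+1 directions in general position are equivalent to the roots e₀−e₁, e₁−e₂, …, e_d−e₀ of type A_d. So the number d+2 above is optimal.

The proof of Theorem B needs only a topological condition on how the two boundaries meet (Theorem 5). For irreducible U it also covers pairs of polytopes with no overlapping facets.

**Corollary C.** *The class of analytic convex bodies is determined by:*

1. *any seven directions in general position in ℝ³;*
2. *any five rational directions in general position in ℝ³;*
3. *any d+2 directions in general position in ℝ^d, if d = 5 or d ≥ 9.*

*None of these numbers can be lowered.*

Section 7 gives a consequence for convex subsets of lattices and quasicrystals.

I do not settle the seven-direction question for arbitrary convex bodies. It is answered here for all bodies outside countably many classes of directions, and for all directions when both bodies are analytic.

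### Method

As in [GM], we pair the components of K△L and consider their centroids. The planar proof then uses the cyclic order of these components, which has no analogue in space. The new ingredient is a second vector attached to each component: the vector area of its interface with K∩L. Centroids and vector areas turn out to be dual. They exhibit U as a direct summand of a configuration of rational subspaces, and both theorems are derived from this fact.

## 2. Normal form of a set of directions

Let U be irreducible. Choose a basis from U and use it as the standard basis. Write the remaining vectors as the columns of a matrix (u_{ij}). Consider the bipartite graph on its rows and columns with an edge ij whenever u_{ij} ≠ 0. This graph is connected, by irreducibility.

Fix a spanning tree, and rescale rows and columns so that u_{ij} = 1 on its edges. We call the result the *normal form* of U.

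Suppose a complex matrix g maps each vector of a normal form (u_{ij}) to a multiple of the corresponding vector of a normal form (u′_{ij}), with the same basis positions and tree. The entries may be complex. Then g = diag(g_i), and g_i u_{ij} = c_j u′_{ij} for some scalars c_j. The tree edges force all the g_i and c_j to be equal. This proves two facts.

- **(N1)** A complex matrix having every vector of a normal form as an eigenvector is scalar.
- **(N2)** Normal forms with the same basis positions and tree are equivalent over ℂ only if they are equal.

Passing to the normal form uses only field operations. So the field generated by its entries is the field k(U) defined above.

## 3. Centroids and vector areas

Throughout this section K ≠ L have the same X-rays in the directions of U, and U consists of at least two unit vectors.

An X-ray in direction u determines the volume and the projection of the centroid to u^⊥. Hence K and L have the same volume and the same centroid. In particular J = K∩L is a convex body. Put S = ∂J.

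A *cell* is a connected component of one of the open sets
$$A=(\operatorname{int}K)\setminus L,\qquad B=(\operatorname{int}L)\setminus K.$$
Both sets are nonempty. The *base* of a cell C is
$$S_C=\begin{cases}\overline C\cap\partial L\cap\operatorname{int}K,& C\subset A,\\ \overline C\cap\partial K\cap\operatorname{int}L,& C\subset B.\end{cases}$$
Let x_C be the centroid of C. With ν the outer unit normal of J, put
$$N_C=\int_{S_C}\nu\,d\mathcal H^{d-1}.$$
None of these definitions refers to a direction.

**Lemma 1.** *For each u ∈ U the cells can be divided into upper and lower cells, exchanged by a volume-preserving involution σ_u, in such a way that*
$$x_C-x_{\sigma_uC}=t_u(C)\,u,\qquad N_{\sigma_uC}\cdot u=-N_C\cdot u .$$
*The numbers t_u(C) and N_C·u are positive for upper cells and negative for lower cells.*

*Proof.* Write points as y+su with y ∈ u^⊥. The projections of K and L to u^⊥ have the same interior Ω. Over y ∈ Ω their chords are intervals [a_K,b_K] and [a_L,b_L], whose endpoints are locally Lipschitz functions of y. Equality of the X-rays allows us to put
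$$\ell=b_K-a_K=b_L-a_L>0,\qquad h=b_K-b_L=a_K-a_L .$$

The sets A and B lie over Ω. Their fibres are empty where h = 0. Where h > 0 the fibres are, respectively,
$$(\max(a_K,b_L),\,b_K)\quad\text{and}\quad(a_L,\,\min(b_L,a_K)).$$
Where h < 0 the roles of K and L are exchanged. In both cases one fibre is the translate of the other by max(|h|,ℓ).

Let ω be a component of {y ∈ Ω : h(y) ≠ 0}. The parts A_ω and B_ω of A and B over ω are open and connected. As ω varies, they are therefore exactly the cells. Let σ_u exchange A_ω and B_ω. Call A_ω upper if h > 0 on ω, and call B_ω upper otherwise. The assertions about volumes and centroids follow from Fubini's theorem.

Next consider the bases. The interior of the projection of J is Ω′ = {y ∈ Ω : |h| < ℓ}. Over Ω′ the upper and lower boundaries of J are the graphs of
$$b_J=\min(b_K,b_L),\qquad a_J=\max(a_K,a_L).$$
A point lies in ∂L ∩ int K exactly when s = b_L and 0 < h < ℓ, or s = a_L and −ℓ < h < 0. The symmetric statement holds for ∂K ∩ int L. Consequently:

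(∗) *The base of the upper cell over ω is the graph of b_J over ω∩Ω′. The base of the lower cell is the graph of a_J over the same set.*

The open set ω∩Ω′ is nonempty. If ω = Ω, this holds because J has interior points. Otherwise ω has a boundary point in Ω, and at that point h = 0 < ℓ.

The area formula now gives N_C·u = ±𝓗^{d−1}(ω∩Ω′), with the plus sign for the upper cell and the minus sign for the lower cell. ∎

The proof also shows that the bases are nonempty and partition S ∖ (∂K∩∂L).

The cells in an orbit of the group generated by the σ_u are disjoint and have equal positive volume. So **every orbit is finite**.

Let P be a finite nonempty invariant set of cells, and let V = ℝ^P with its standard inner product. Each σ_u acts orthogonally on V. Put
$$V_u=\{f\in V: f(\sigma_uC)=-f(C)\text{ for all }C\in P\}.$$
Define linear maps X: V → ℝ^d and Y: ℝ^d → V by
$$Xf=\sum_{C\in P}f(C)\,x_C,\qquad (Yv)(C)=N_C\cdot v .$$
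Call f ∈ V_u *u-positive* if it is strictly positive on all cells of P that are upper for u.

**Proposition 2.** *For each u ∈ U:*

1. *Yu belongs to V_u and is u-positive.*
2. *XV_u ⊂ ℝu, and X maps u-positive vectors to positive multiples of u.*

*If U is irreducible, then XY = λI for some λ > 0.*

*Proof.* Part 1 is contained in Lemma 1. For f ∈ V_u, grouping the cells in pairs gives
$$Xf=\sum_{C\text{ upper}}f(C)\,(x_C-x_{\sigma_uC})=\Big(\sum_{C\text{ upper}}f(C)\,t_u(C)\Big)u .$$
This proves part 2. So every u ∈ U is an eigenvector of XY with positive eigenvalue, and (N1) applies. ∎

**Reduction to irreducible sets.** In general the span of U is a direct sum E₁⊕…⊕E_r, where U is the union of the sets U_j = U∩E_j and each U_j is irreducible in E_j.

Choose z ∈ A. For u ∈ U, the line z+ℝu lies over Ω, so it meets the interiors of both bodies. The sections of K and L by z+E_j are thus different convex bodies with the same X-rays in the directions of U_j. If K and L are analytic, so are these sections, because an affine subspace through an interior point meets the boundary transversally.

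If every U_j has algebraic coordinates in some basis of E_j, then U has algebraic coordinates in some basis of ℝ^d. If every U_j is of Coxeter type, then so is U, by taking the product group. Both properties are trivial when dim E_j = 1. It therefore suffices to prove Theorem A, and the "only if" part of Theorem B, for irreducible U.

## 4. Proof of Theorem A

Let V be a complex vector space with subspaces V₁,…,V_m. Call a tuple (u₁,…,u_m) of nonzero vectors in ℂ^d a *retract* of this system if there are linear maps X: V → ℂ^d and Y: ℂ^d → V with
$$Yu_i\in V_i,\qquad XV_i\subset\mathbb Cu_i,\qquad XY=I. \tag{1}$$
The next lemma is a case of the Krull–Schmidt theorem. We give a direct proof.

**Lemma 3.** *Up to equivalence, at most (dim V)/d retracts have the property stated in (N1).*

*Proof.* Let U¹,…,U^q be inequivalent retracts with this property, with maps X_j and Y_j. The matrix T_{jk} = X_jY_k maps each vector of U^k to a multiple of the corresponding vector of U^j. For j ≠ k it must therefore be singular.

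Consider a cyclic product
$$T_{j_1j_2}T_{j_2j_3}\cdots T_{j_rj_1}$$
in which adjacent indices differ. It has all vectors of U^{j₁} as eigenvectors, so it is scalar. It is also singular, so it is zero.

Write the qd × qd block matrix (T_{jk}) as I+R, where R has zero diagonal blocks. We have shown that tr R^r = 0 for every r ≥ 1. Hence R is nilpotent and I+R is invertible. Since I+R = (X_jY_k) factors through V, we get qd ≤ dim V. ∎

**Lemma 4.** *In the setting of §3, some orbit has at most (2d(d+1))^d δ^{1−d} cells, where δ = δ(K,L).*

*Proof.* Put the common centroid at the origin. Let η ∈ (0,1) be the least number with (1−η)K ⊂ L. Then
$$\delta=2|K\setminus L|/|K|\le 2\big(1-(1-\eta)^d\big)\le 2d\eta .$$

By minimality, there is a nonzero linear functional ξ with max_K ξ = M and max_L ξ = (1−η)M. Choose z ∈ K with ξ(z) = M. Since K has centroid 0, the classical inclusion −K ⊂ dK gives min_K ξ ≥ −dM.

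Put θ = η/(d+1). The open convex set z+θ(int K−z) lies in int K. On it we have ξ > M−θ(d+1)M = (1−η)M, so it misses L. It therefore lies in a single cell, whose volume is at least θ^d|K|.

If the orbit of this cell has n elements, then nθ^d ≤ δ. Since θ ≥ δ/(2d(d+1)), the lemma follows. ∎

*Proof of Theorem A.* Let U be irreducible, and let K ≠ L have the same X-rays in its directions. Let P be the orbit given by Lemma 4, and let n be its size.

Rescale Y and change coordinates in ℝ^d. By Proposition 2, the normal form of U is then a retract of ℂ^P with the subspaces V_u⊗ℂ.

These subspaces are defined over ℚ, since V_u is spanned by the vectors e_C−e_{σ_uC}. So the conditions (1) are polynomial equations with rational coefficients in the entries of X, Y and U.

Let φ: k(U) → ℂ be any field embedding. Extend it to the finitely generated field obtained by adjoining the entries of X and Y. Applying φ to (1) shows that φ(U) is a retract of the *same* system of subspaces.

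The tuple φ(U) is in normal form, so it satisfies (N1). By (N2), different embeddings give inequivalent tuples. Lemma 3 shows that k(U) has at most n/d embeddings in ℂ.

A finitely generated field that is not algebraic over ℚ has infinitely many such embeddings. Hence k(U) is a number field of degree at most n/d. This proves part 1, and with the reduction in §3 it proves the first assertion of the theorem.

For part 2, the condition δ ≥ ε bounds n in terms of d and ε. There are only finitely many m-tuples of involutions on a set of bounded size. By Lemma 3, each accounts for finitely many classes of U over ℂ. Real irreducible tuples that are equivalent over ℂ have the same normal form, so they are equivalent over ℝ. ∎

## 5. Proof of Theorem B

**Theorem 5.** *Let U be irreducible, and let K ≠ L be convex bodies with the same X-rays in the directions of U. Suppose that:*

- **(T1)** *there are finitely many cells;*
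- **(T2)** *∂K∩∂L has empty interior in S = ∂(K∩L);*
- **(T3)** *S contains no segment parallel to a direction of U.*

*Then U is of Coxeter type.*

We shall find a subspace of V on which every σ_u acts as a reflection. The Perron–Frobenius theorem takes the place of Darboux's iteration of midpoint polygons, which is used in [GM].

*Proof.* Let P be the set of all cells, and use the notation of Proposition 2.

*Step 1: involutions of S.* Fix u ∈ U. Let S_u^+ and S_u^- be the graphs of b_J and a_J over Ω′. They are disjoint, connected and open in S. Let S_u^0 be the rest of S.

By (T3), each chord of J over a point of ∂Ω′ is a single point. So exchanging the endpoints of the chords parallel to u defines an involution s_u of S. It exchanges S_u^+ and S_u^- and fixes S_u^0 pointwise.

This involution is continuous on S_u^±, because a_J and b_J are continuous. If x_k → x ∈ S_u^0, then every limit point of s_u(x_k) lies in J∩(x+ℝu) = {x}. So s_u is a homeomorphism. By (∗), it maps S_C onto S_{σ_uC}.

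*Step 2: an invariant operator.* Define the *type* of x ∈ S to be
$$Q(x)=\{C\in P: x\in\overline{S_C}\}.$$
By (T1) and (T2) the closures of the bases cover S, so every type is nonempty. Let 𝒬 be the family of subsets of P that occur as types. Define a symmetric operator H on V by
$$\langle Hf,f\rangle=\sum_{Q\in\mathcal Q}\Big(\sum_{C\in Q}f(C)\Big)^2 .$$
Since Q(s_ux) = σ_uQ(x), each σ_u permutes 𝒬. Hence H commutes with every σ_u and preserves every V_u.

*Step 3: the restriction of H to V_u.* Let f ∈ V_u. The type of a point of S_u^0 is σ_u-invariant, so f sums to zero on it.

Let 𝒬_u^+ be the family of types of points of S_u^+. These types contain only upper cells. Their images under σ_u are the types of points of S_u^-, which contain only lower cells. Therefore
$$\langle Hf,f\rangle=2\sum_{Q\in\mathcal Q_u^+}\Big(\sum_{C\in Q}f(C)\Big)^2,\qquad \langle f,f\rangle=2\sum_{C\text{ upper}}f(C)^2 .$$
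Identify V_u with the space of functions on the upper cells. Then H restricted to V_u has the symmetric nonnegative matrix with entries
$$\#\{Q\in\mathcal Q_u^+ : C,C'\in Q\}.$$

This matrix is irreducible. Otherwise the upper cells would split into two nonempty classes such that no type in 𝒬_u^+ meets both. The closures of their bases would then divide the connected set S_u^+ into two disjoint nonempty relatively closed sets.

By the Perron–Frobenius theorem, the largest eigenvalue μ_u of H on V_u is simple and has a u-positive eigenvector r_u.

*Step 4: the eigenvalues μ_u are all equal.* Put μ = max_u μ_u and E = ker(H−μI). Let Π be the orthogonal projection of V onto E. It commutes with each σ_u, so ΠYu ∈ E∩V_u.

If μ_u < μ, then E∩V_u = 0, so XΠYu = 0.

If μ_u = μ, then E∩V_u = ℝr_u. Both Yu and r_u are u-positive, so
$$\langle\Pi Yu,r_u\rangle=\langle Yu,r_u\rangle>0.$$
Thus ΠYu is a positive multiple of r_u. By Proposition 2, XΠYu is a positive multiple of u.

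So every u ∈ U is an eigenvector of XΠY, and this matrix is scalar by (N1). The second case occurs for at least one u, so the scalar is positive. Hence the second case occurs for every u. In particular, Φ = ΠY is injective and maps each u to a positive multiple of r_u.

*Step 5: the reflection group.* On E, the orthogonal involution σ_u has (−1)-eigenspace ℝr_u. It is therefore the orthogonal reflection with root r_u. It preserves every subspace of E containing r_u, and so it preserves Φ(ℝ^d).

Thus Φ⁻¹σ_uΦ is a reflection of ℝ^d with root u. These reflections generate a finite group, because the σ_u are permutations of the finite set P. ∎

*Proof of Theorem B.* Suppose that K ≠ L are analytic and have the same X-rays. By §3 we may assume that U is irreducible. We check the hypotheses of Theorem 5.

- The sets A and B are bounded and semianalytic. Such sets have finitely many components [BM, §2]. This gives (T1).
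- The radial functions of K and L about their common centroid are different analytic functions on the connected unit sphere. They agree on no nonempty open set. This gives (T2).
- A segment in S would have a subsegment in ∂K or in ∂L. By analytic continuation, that compact hypersurface would contain a whole line, which is impossible. This gives (T3).

So U is of Coxeter type.

The converse is a smooth form of the familiar symmetry construction. Let W be a finite group generated by reflections, among whose roots are the directions of U. Choose coordinates in which W is orthogonal. Let Δ(x) = ∏(α·x), the product being over one root α for each reflection in W. Every reflection in W sends Δ to −Δ [Hu, §3.13].

For small ε > 0, the functions 1+εΔ and 1−εΔ on the unit sphere are the radial functions of two different analytic convex bodies. Every reflection in W exchanges these bodies. A reflection with root u acts isometrically on each line parallel to u. So the two bodies have the same X-rays in all directions of U. ∎

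**Remark.** Theorem 5 also applies to polytopes K and L with dim(∂K∩∂L) ≤ d−2. Conditions (T1) and (T2) are clear. If (T3) failed, J would have a facet parallel to some u ∈ U. By (∗) this facet would meet no base, so it would lie in ∂K∩∂L, a contradiction.

## 6. Proof of Corollary C

Let U be of Coxeter type and in general position, with at least d+1 elements. The finite group generated by the corresponding reflections is irreducible, because U is. By the classification of finite reflection groups [Hu, Ch. 2]:

- for d = 5 or d ≥ 9, it has type A_d, B_d or D_d;
- for d = 3, it has type A₃, B₃ or H₃, and the root lines of A₃ are among those of B₃.

**Part 3.** The roots of A_d, B_d and D_d are vectors in ℝ^n, with n ∈ {d, d+1}, that have at most two nonzero coordinates. No coordinate vanishes identically on their span.

Suppose U has d+2 elements. By general position, each coordinate vanishes on at most d−1 of them, so it is nonzero on at least three. Hence 3d ≤ 3n ≤ 2(d+2), which gives d ≤ 4. Optimality was noted after Theorem B.

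**Type B₃.** The determinant of three vectors of the form e_i or e_i±e_j is an integer of absolute value less than 3. So general position survives reduction modulo 3. Five vectors in general position in 𝔽₃³ would have a normal form ending in (1,t₂,t₃), with 1, t₂, t₃ distinct and nonzero. This is impossible, so U has at most four elements. For parts 1 and 2, only H₃ remains.

**Part 1.** Let τ be the golden ratio. The 15 root lines of H₃ are spanned by e₁, e₂, e₃ and the cyclic permutations of (1,±τ,±τ²). Each lies in exactly two of the six planes perpendicular to the fivefold axes of the icosahedron. Each of these planes contains at most two members of U. Counting incidences shows that U has at most six elements.

Six is attained by e₁, e₂, e₃ and the cyclic permutations of (−1,τ,τ²). Indeed, the circulant matrix of this last vector has nonzero entries and nonzero determinant. Its 2 × 2 minors are, up to sign, 1−τ³, 2τ² and τ⁴+τ.

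**Part 2.** Suppose five roots of H₃ in general position are equivalent to rational directions. Projecting along any one of them maps the other four to distinct directions with rational cross ratio. The group is transitive on root lines, so it suffices to compute the projection along e₃.

After rescaling, the other roots project to the slopes 0, ∞, ±1 and ±τ³. The slopes 0 and ∞ come only from e₁ and e₂, which are the only root directions orthogonal to e₃. Note that
$$(\tau^3-1)/(\tau^3+1)=\tau^{-1}.$$
In a suitable order, the four slopes other than 0 and ∞ have cross ratio τ⁻². Four slopes that include exactly one of 0 and ∞ have, in a suitable order, cross ratio ±τ or ±τ⁻¹. All these numbers are irrational.

So whenever U contains a root direction, it contains both root directions orthogonal to it. Then U is a disjoint union of orthogonal triples, and it cannot have five elements. Four directions in general position always fail, so five is optimal. ∎

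## 7. Lattices and quasicrystals

A finite subset F of a set Λ ⊂ ℝ^d is *convex* if F = Λ ∩ conv F. Its discrete X-ray in direction u counts its points on each line parallel to u.

Suppose that Λ has *uniform density* c > 0. This means that the number of its points per unit volume in an axis-parallel cube tends to c as the side length grows, uniformly in the position of the cube. Lattices and regular model sets have this property [S]. In particular, so do the regular cyclotomic and icosahedral model sets of [H1, H2].

**Corollary 6.** *Fix m and ε > 0. Let U be an irreducible m-tuple outside the finitely many classes in Theorem A(2). For every κ > 0 there is an R with the following property. Let F and F′ be convex subsets of Λ with the same discrete X-rays in the directions of U. If diam F ≥ R and conv F contains a ball of radius κ·diam F, then*
$$\#(F\triangle F')<\varepsilon\,\#F .$$

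*Proof.* Otherwise there are counterexamples F_k, F′_k with r_k = diam F_k → ∞. Translate a point of F_k to the origin and scale by 1/r_k. The rescaled sets F′_k stay bounded, since they have the same projections as F_k along two nonparallel directions.

Pass to a subsequence along which the rescaled convex hulls converge to compact convex sets K and L. The set K contains a ball of radius κ.

Give each rescaled point of Λ the mass r_k^{−d}/c. These measures converge vaguely to Lebesgue measure. Boundaries of convex sets are null, so the restrictions to F_k and F′_k converge weakly to Lebesgue measure on K and on L. For the same reason,
$$\#(F_k\triangle F_k')/\#F_k\longrightarrow |K\triangle L|/|K| .$$

The two limit measures have the same projection along every u ∈ U. So L is a convex body, and the X-rays of K and L agree almost everywhere. They then agree everywhere, because an X-ray is concave and upper semicontinuous on the projection of the body. Since δ(K,L) ≥ ε, this contradicts the choice of U. ∎

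Thus in ℝ³, for each ε, all but finitely many classes of five directions in general position determine large convex pieces of a crystal or quasicrystal, of bounded eccentricity, up to a fraction ε of their points. Exact uniqueness in the discrete setting is not claimed.
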